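\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sX}{\mathscr{X}}

\begin{document}

\title{Top-Dimensional Simplices in Divisible Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

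\begin{abstract}
We give a structure theorem, valid in every codimension, for the properly embedded simplices of largest dimension in a divisible convex domain. The quotient manifold contains finitely many closed totally geodesic submanifolds, each reducible or locally symmetric of higher rank, which carry all such simplices that can be turned about a codimension-$2$ face. Every other minimal set of top-dimensional simplices is a virtual torus, and every other ergodic invariant measure is carried by one.
\end{abstract}

\maketitle

\section{Introduction}

A properly convex domain $\Omega\subset\RP^d$ is \emph{divisible} if a discrete group $\Gamma$ of projective transformations acts on it with compact quotient. Passing to a subgroup of finite index, we take $\Gamma$ torsion-free, so that $M=\Gamma\backslash\Omega$ is a closed manifold. A \emph{section} of $\Omega$ is a non-empty intersection with a projective subspace. It is \emph{periodic} if its stabilizer in $\Gamma$ acts cocompactly on it. In that case it covers a closed immersed totally geodesic submanifold of $M$. A section which is a simplex is a \emph{flat}.

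As in non-positive curvature, flats measure the failure of $M$ to be negatively curved, and one would like to locate them in $M$. For irreducible $\Omega$, Benoist showed that when $d=3$ the $2$-flats project to finitely many virtual tori \cite{Ben4}, and Bobb proved the same for flats of codimension $1$ whenever $d\ge3$ \cite{Bobb}. Both arguments use that these flats are disjoint and separate $\Omega$. In higher codimension, Islam and Zimmer obtain finiteness if the flats are assumed to be isolated \cite{IZrel}, or if every boundary face has dimension at most $1$ \cite{IZone}. At the other extreme, Zimmer proved that if every line lies in a flat of dimension at least $2$, then $\Omega$ is reducible or symmetric \cite{Zim}.

Without such hypotheses, flats need not be isolated or periodic. Blayac and Viaggi construct irreducible divisible domains containing cones over ellipsoids \cite{BV}, and every line in the base spans a flat with the apex. Flats also move continuously in the \emph{higher rank symmetric domains}, the projective models of the symmetric spaces of $\mathrm{SL}_k(\R)$, $\mathrm{SL}_k(\mathbb{C})$, $\mathrm{SL}_k(\mathbb{H})$ for $k\ge3$, and of $E_{6(-26)}$. We show that, for flats of the largest dimension, these two phenomena account for all non-periodic recurrence, and that they are confined to finitely many closed submanifolds.

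Let $r$ be the largest dimension of a flat in $\Omega$. Then $r\ge2$ unless $\Omega$ is strictly convex. Let $\sF$ be the space of $r$-flats, with the geometric topology. A \emph{hinge} is a section which is the join of an $(r-2)$-simplex and a convex domain of dimension $2$. It is swept out by a two-parameter family of $r$-flats, which we call \emph{hinged}. A \emph{pointed flat} is an $r$-flat with a base point and an ordering of its vertices. Pointed flats modulo $\Gamma$ form a compact space, on which $\R^r$ acts by translating the base point.

\begin{maintheorem}
Let $\Gamma$ divide $\Omega\subset\RP^d$, and suppose $r\geq2$. There is a family $\sX$ of periodic sections, consisting of finitely many $\Gamma$-orbits, with the following properties.
\begin{enumerate}
\item Each member of $\sX$ is a higher rank symmetric domain, or is a join $Y*Y'$ in which $Y$ is either a higher rank symmetric domain or strictly convex of dimension at least $2$.
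\item Every hinge lies in a member of $\sX$. An $r$-flat lies in a member of $\sX$ if and only if it is hinged.
\item A closed $\Gamma$-invariant subset of $\sF$ with no hinged flat consists of isolated points of $\sF$, and projects to finitely many virtual $r$-tori. In particular, a minimal closed invariant subset of $\sF$ projects onto a virtual torus or into the image of one member of $\sX$.
\item Every ergodic $\R^r$-invariant probability measure on the space of pointed flats modulo $\Gamma$ is carried by one periodic flat, or by the flats in one member of $\sX$.
\end{enumerate}
\end{maintheorem}

Members of $\sX$ have dimension greater than $r$. So $\sX$ is empty if $\Omega$ is irreducible and $r=d-1$, and (3) recovers the finiteness theorems of Benoist and Bobb. It is also empty in the setting of \cite{IZone}. In general, (1) and (3) show that a closed convex projective manifold which is not strictly convex contains a closed totally geodesic submanifold of higher rank.

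The closest Riemannian result is the theorem of Bangert and Schroeder on flat tori in real analytic manifolds of non-positive curvature \cite{BS}. From it we take the strategy of isolating a maximal singular configuration. Our limits of rescalings go back to Benz\'ecri \cite{Benz}. Flowing two nearby flats until they differ along a single root is a standard device for diagonal actions; see for example \cite{LW}.

\subsection{Outline of the proof}

We study \emph{fans}: families of $r$-flats in which one facet is fixed, while the opposite vertex moves independently towards several of the other vertices. Each direction of motion is a \emph{petal}.

\begin{enumerate}
\item A fan whose generic edges are unexpectedly large has a limit contained in a larger fan (Lemma \ref{lem:growth}). When this does not happen, \textbf{the moving vertices of nearby fans sweep out the same set} (Proposition \ref{prop:stable}). This replaces the disjointness of flats in codimension $1$.
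\item \textbf{A maximal fan with at least two petals spans a symmetric factor of a periodic section} (Lemma \ref{lem:symmetric}). The moving vertex is first shown to be parametrized by quadratic polynomials.
\item By Margulis superrigidity, \textbf{the flats lying in such fans form an open and closed set} (Proposition \ref{prop:many}). They can therefore be set aside.
\item \textbf{The remaining fans lie in finitely many orbits of periodic joins} (Proposition \ref{prop:one}).
\item \textbf{Two nearby flats can only separate in the presence of hinges}, which gives the dynamical statements (Section \ref{sec:main}).
\end{enumerate}

\section{Background}

\subsection{Cones and standing notation}

Let $V=\R^{d+1}$, and let $K\subset V$ be a closed convex cone over $\overline\Omega$, with dual cone $K^*\subset V^*$. Lift $\Gamma$ to matrices of determinant $\pm1$ preserving $K$, and put $G=\R_+\times\Gamma$, where $\R_+$ is the group of positive scalars. Then $G$ acts properly and cocompactly on $\inte K$, and also on $\inte K^*$ \cite{Vin1}. Whatever we prove for $K$ thus holds for $K^*$. Throughout, $n=r+1\geq3$. Interiors and boundaries of cones are relative to their spans.

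Write $w\le w'$ if $w'-w\in K$. For $y\in K$ let $[0,y]=\{w: 0\le w\le y\}$, and let $F(y)=\R_+[0,y]$ be the smallest face containing $y$. Faces are not assumed to be exposed. The quantity
$$\|w\|_y=\inf\{t>0: \pm w\le ty\}$$
is finite exactly on $\spn F(y)$, and it decreases when $y$ increases. For $x\in\inte K$ it is a norm on $V$, and
\begin{equation}\label{eq:limit}
\|w\|_y=\lim_{\epsilon\to0}\|w\|_{y+\epsilon x}.
\end{equation}
The dual norm, also written $\|\cdot\|_x$, increases with $x$, and $\|\eta\|_x=\eta(x)$ for $\eta\in K^*$.

To \emph{renormalize} at a sequence $x_\nu\in\inte K$ is to pass to a subsequence and apply elements $g_\nu\in G$ for which $g_\nu x_\nu$ converges in $\inte K$. Vectors and covectors bounded for $\|\cdot\|_{x_\nu}$ then subconverge. We identify sections with the closed cones over them, so that joins become direct sums.

\subsection{Divisible cones}

A cone is \emph{symmetric} if it is homogeneous and self-dual; see \cite{FK}. An irreducible symmetric cone $Y$ has a rank $k$. If $k\geq2$, its faces of rank $2$ are Lorentz cones of a common dimension $a+2\geq3$, and its extreme rays form a connected analytic manifold of dimension $(k-1)a$. The identity component $\Aut(Y)^\circ$ is transitive on $k$-tuples of extreme vectors with interior sum. Higher rank symmetric domains correspond to $k\ge3$.

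\begin{theorem}[Vey \cite{Vey}, Benoist \cite{Ben2}]\label{thm:Vey}
Let $X$ be a periodic section with stabilizer $\Lambda<G$, and let $X=X_1\oplus\dots\oplus X_p$ be its decomposition into irreducible cones. Each $X_i$ is divisible, and either $X_i$ is symmetric or $\Aut(X_i)/\R_+$ is discrete. The group $\Lambda$ contains a cocompact subgroup of the group $\R_+^p$ of homotheties of the factors. The subgroup of $\Lambda$ preserving all the $X_i$ acts irreducibly on each $\spn X_i$.
\end{theorem}

\begin{theorem}[Islam--Zimmer \cite{IZ3}]\label{thm:IZ}
Let $\gamma\in G$ be non-scalar. The eigenvectors of $\gamma$ lying in $K$ span a subspace which meets $\inte K$. The centralizer of $\gamma$ in $G$ acts cocompactly on the interior of the resulting section $X_\gamma$.
\end{theorem}

By Theorem \ref{thm:Vey}, applied to the centralizer acting on $X_\gamma$, the element $\gamma$ is scalar on each irreducible factor of $X_\gamma$.

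The Hilbert translation length of $\gamma\in\Gamma$ is $\frac12\log(\rho(\gamma)\rho(\gamma^{-1}))$, where $\rho$ is the spectral radius \cite[Proposition 2.1]{CLT}. As $M$ is closed, this is bounded away from $0$ for $\gamma\ne1$.

\subsection{Two rigidity theorems}

The first is a consequence of the entropy criterion \cite[Theorem 9.7]{MT}, since $a$ and $a^{-1}$ have equal entropy.

\begin{theorem}[Margulis--Tomanov]\label{thm:MT}
Let $\Delta$ be a discrete subgroup of a connected adjoint simple Lie group $S$. Let $a\ne1$ be $\R$-diagonalizable with positive eigenvalues, and let $U^\pm$ be its horospherical subgroups. A probability measure on $\Delta\backslash S$ invariant under $a$ and $U^+$ is invariant under $U^-$, and hence under $S$.
\end{theorem}

\begin{theorem}[Margulis \cite{Mar}; see {\cite[Corollary 16.4.1]{Mor}}]\label{thm:super}
Let $\Delta$ be an irreducible cocompact lattice in a connected adjoint semisimple group $S$ without compact factors and of real rank at least $2$. Then $\Delta$ has finite abelianization. For any representation $\iota\colon\Delta\to\GL(V)$ there are a finite cover $\tilde S$ and a continuous representation $\pi\colon\tilde S\to\GL(V)$ such that $\pi(\delta)^{-1}\iota(\delta)$ stays in a compact subgroup for $\delta$ in a finite index subgroup of the preimage of $\Delta$.
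\end{theorem}

\section{Frames, duality, and fans}

\subsection{Frames}

Vectors $v_1,\dots,v_p\in K$ and $\xi_1,\dots,\xi_p\in K^*$ form a \emph{biorthogonal system} if $\xi_j(v_i)=\delta_{ij}$. The $v_i$ are the vertices of a flat exactly when their sum is interior and they belong to such a system.

\begin{lemma}\label{lem:chain}
A strictly increasing chain of non-zero faces of $K$ has at most $n$ terms.
\end{lemma}

\begin{proof}
Let $F(u_1)\subsetneq\dots\subsetneq F(u_p)=K$ be a chain and fix $\epsilon>0$. Inductively choose $w_i\in\R_+u_i$ so small that $\xi_j(w_i)<\epsilon$ for $j<i$. Since $w_1+\dots+w_{i-1}-\epsilon w_i\notin K$, there is $\xi_i\in K^*$ with $\xi_i(w_i)=1$ and $\xi_i(w_1+\dots+w_{i-1})<\epsilon$. Let $\epsilon\to0$ and renormalize at $\sum w_i$. The limit is a flat with $p$ vertices.
\end{proof}

A biorthogonal system gives the strictly increasing chain $F(v_1+\dots+v_i)$. So its length is at most $n$, the number $n$ is the same for $K^*$, and in a system of length $n$ both $\sum v_i$ and $\sum\xi_i$ are interior. In that case we call $f=(v_1,\dots,v_n)$ a \emph{frame}, and $(\xi_1,\dots,\xi_n)$ its \emph{dual frame}. We write $v_I=\sum_{i\in I}v_i$ and $x(f)=\sum v_i$.

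\begin{lemma}\label{lem:frame}
Let $f$ be a frame.
\begin{enumerate}
\item For every $I$, we have $F(v_I)=K\cap\bigcap_{j\notin I}\ker\xi_j$.
\item Each $v_i$ is extreme, and the dual frame is unique.
\item The \emph{edge} $E_{ij}=F(v_i+v_j)$ and the \emph{dual edge} $E^*_{ij}=F(\xi_i+\xi_j)$ are strictly convex: their non-zero proper faces are rays.
\end{enumerate}
\end{lemma}

\begin{proof}
List the indices in $I$ first. Follow the faces $F(v_1+\dots+v_i)$ up to $F(v_I)$, and continue with the faces $K\cap\bigcap_{j>i}\ker\xi_j$ for $i\geq|I|$. If (1) failed, this chain would have $n+1$ non-zero terms. Likewise no face can be inserted in a chain $F(v_i)\subset E_{ij}\subset\cdots$ of length $n$. The remaining claims follow from these facts applied to $K^*$.
\end{proof}

So passing to the dual frame is a homeomorphism, and $G$ acts properly and cocompactly on frames. The quotient is the space of pointed flats modulo $\Gamma$, and the action of $\R^r$ is by rescaling the $v_i$. Compactness gives a constant $c$ such that for every frame
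\begin{equation}\label{eq:bound}
\|w\|_{x(f)}\le c\sum\nolimits_i\xi_i(w)\qquad(w\in K).
\end{equation}

The next lemma is our source of periodic joins.

\begin{lemma}\label{lem:center}
Let $\sS$ be a closed set of frames, invariant under rescaling, on which a group $\Lambda$ with $\R_+<\Lambda<G$ acts cocompactly. Suppose $\Lambda$ preserves $F=F(v_J)$ for some $f\in\sS$ and some non-empty proper subset $J$ of the indices. Then there is $\gamma$ in the center of $\Lambda$ such that $X_\gamma$ contains every frame of $\sS$, and eigenvectors of $\gamma$ in $F$ have larger eigenvalues than those in $K\setminus F$.
\end{lemma}

\begin{proof}
The group $\Lambda$ also preserves the annihilator $F'=F(\xi_{J^c})$ of $F$ in $K^*$. Multiply the $v_j$, $j\in J$, by $t_\nu\to\infty$, and renormalize by $g_\nu\in\Lambda$ to a frame $f^\infty$. Then $v_J^\infty\in F$ and $\xi^\infty_{J^c}\in F'$, and by Lemma \ref{lem:frame}(1) these are interior points of $F$ and $F'$. So along a subsequence $t_\nu g_\nu$ converges in $\Aut(F)$ and $g_\nu$ converges in $\Aut(F')$. For $\mu\gg\nu\gg1$, put $\gamma=g_\mu^{-1}g_\nu$ and $t=t_\mu/t_\nu$. Then $t$ is large, $\gamma/t$ is close to the identity on $\spn F$, and $\gamma$ is close to the identity on $\spn F'$.

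For $h\in\Lambda$, an eigenvector of $h$ in $K$ either lies in $F$ or is non-zero as a functional on $\spn F'$. Its eigenvalue is accordingly an eigenvalue of $h$ on $\spn F$, or of the transpose of $h$ on $\spn F'$. This gives the claim about eigenvalues. Fix finitely many $\lambda\in\Lambda$ spanning the linear span of $\Lambda$. The commutators $[\gamma,\lambda]\in\Gamma$ and their inverses are close to the identity on both spaces, so by Perron--Frobenius their spectral radii are close to $1$. They are therefore trivial, and $\gamma$ is central.

Now $\Lambda$ preserves $X_\gamma$. So there is $c$ such that for each frame $f'\in\sS$ some $y\in X_\gamma$ satisfies $x(f')\le y\le c\,x(f')$. Shrinking all vertices of $f'$ but one shows that the remaining vertex, being extreme, lies in $X_\gamma$.
\end{proof}

\subsection{Fans}

\begin{definition}
Let $f$ be a frame. For $2\le j\le n$, let $Q_j$ be the intersection of $E^*_{1j}$ with a linear subspace containing $\xi_1$ and $\xi_j$, and put
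$$\Sigma_j=\{\eta\in\partial Q_j:\eta(v_j)=1\}.$$
We call $\phi=(f,Q_2,\dots,Q_n)$ a \emph{fan} with \emph{base} $f$ if for every choice of $\eta_j\in\Sigma_j$ there is $z\in K$ with $\xi_1(z)=1$ and $\eta_2(z)=\dots=\eta_n(z)=0$. The set $N=N(\phi)$ of these $z$ is the \emph{leaf}, and the $\eta_j$ are the \emph{coordinates} of $z$. The \emph{size} of $\phi$ is $(m_2,\dots,m_n)$, where $\dim Q_j=m_j+2$. An index $j$ with $m_j>0$ is a \emph{petal}.
\end{definition}

The set $\Sigma_j\cong\R^{m_j}$ meets every ray of $\partial Q_j$ except that of $\xi_1$. For $z\in N$, the tuple $(z,v_2,\dots,v_n)$ is a frame with dual $(\xi_1,\eta_2,\dots,\eta_n)$. Hence $N$ is a closed set of extreme vectors, homeomorphic to $\prod\Sigma_j$. The same cones $Q_j$ define a fan over this new frame and over its rescalings; we call this a \emph{change of base}. A \emph{subfan} has the same base and smaller $Q_j$. Every frame carries a \emph{trivial} fan, of size $0$.

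We will use repeatedly that $\xi_1+\sum\eta_j$ is interior to $K^*$ whenever $\eta_j\in E^*_{1j}$ and $\eta_j(v_j)=1$. Indeed $\xi_1+\eta_j$ is then interior to the strictly convex cone $E^*_{1j}$.

\begin{lemma}\label{lem:fan}
\leavevmode
\begin{enumerate}
\item For $z\in N$ we have $\dim F(z+v_j)\ge\dim Q_j$. If equality holds, restriction identifies $Q_j$ with the dual cone of $F(z+v_j)$.
\item A sequence of fans of the same size with convergent bases subconverges to a fan of that size. Every point of the limit $\Sigma_j$ is a limit of points of the approximating $\Sigma_j$, and points of the leaves converge when their coordinates do.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The face $F=F(z+v_j)$ contains $v_j$ and all points of $N$ differing from $z$ only in coordinate $j$. So every element of $\partial Q_j$ vanishes somewhere on $F\setminus0$, while $\xi_1+\eta_j$ is positive there. If $\eta\in\spn Q_j$ is non-negative on $F$, the half-open segment from $\xi_1+\eta_j$ to $\eta$ thus misses $\partial Q_j$, and $\eta\in Q_j$. Both claims follow.

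(2) We may assume the spaces $\spn Q_j^\nu$ converge. Let $Q_j$ be the intersection of the limit with $K^*$. Given $\eta\in\Sigma_j$, choose $\eta^\nu\to\eta$ in $\spn Q^\nu_j$, and $t_\nu$ with $\eta^\nu+t_\nu(\xi^\nu_1+\xi^\nu_j)\in\partial Q_j^\nu$. This functional vanishes at some $w_\nu\in E^\nu_{1j}$ with $(\xi^\nu_1+\xi^\nu_j)(w_\nu)=1$. By \eqref{eq:bound} the $w_\nu$ are bounded, and hence so are the $t_\nu$. For any limit $t$ we have $\eta+t(\xi_1+\xi_j)\in\partial Q_j$, so $t=0$. Thus $\eta$ is a limit of points of $\Sigma_j^\nu$. Points of the leaves with convergent coordinates $\eta_j$ are bounded, since $\xi_1+\sum\eta_j$ is interior in the limit. Their limits show that the $Q_j$ form a fan.
\end{proof}

When equality holds in (1), we say that the $j$-th edge at $z$ is \emph{exact}. A \emph{class} is a closed set of fans of one size, invariant under $G$ and under change of base.

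The compact set $[0,z+v_j]$ depends upper semicontinuously on $z\in N$. By Fort's theorem \cite{Fort}, it depends continuously on $z$ at a residual set of points.

\begin{lemma}[Enlarging a fan]\label{lem:growth}
Let $\phi$ be a fan, and suppose $z\mapsto[0,z+v_j]$ is continuous on $N$ at $v_1$. Multiply all $v_l$ with $l\ne1,j$ by $s\to0$, and let $\phi^\infty$ be a renormalized limit. Then $\phi^\infty$ is a subfan of a fan whose $j$-th cone has dimension $\dim F(v_1+v_j)$.
\end{lemma}

\begin{proof}
Put $E=F(v_1+v_j)$ and let $g_s$ be the renormalizing elements. The maps $g_s^{-1}$ subconverge to a linear map $\pi$ which sends $v_1^\infty,v_j^\infty$ to $v_1,v_j$ and kills the other $v_l^\infty$. As $\pi$ preserves $K$, we have $\pi(K)\subset E$.

Let $z^\infty\in N(\phi^\infty)$ have $j$-th coordinate $\xi_j^\infty$ and arbitrary other coordinates $\eta_l$. Write $z^\infty=\lim g_sz_s$, where $z_s\in N$ has $j$-th coordinate $\xi_j$. Then $z_s\to\pi z^\infty$, a point of $E$ with $\xi_1=1$ and $\xi_j=0$. That is, $z_s\to v_1$. By continuity, each $w\in[0,v_1+v_j]$ is a limit of points $w_s\in[0,z_s+v_j]$. The $g_sw_s$ subconverge to a preimage of $w$ in $[0,z^\infty+v_j^\infty]$. Hence $\pi$ maps $F(z^\infty+v_j^\infty)$ onto $E$.

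Let $Q$ be the pullback under $\pi$ of the dual cone of $E$. It is the intersection of the limit dual edge with a subspace of dimension $\dim E$, and it contains $Q_j^\infty$. By what we just showed, any $\eta\in\partial Q$ with $\eta(v_j^\infty)=1$ vanishes at some $w\in F(z^\infty+v_j^\infty)$ with $\pi w\neq0$. This $w$ is killed by the $\eta_l$. It is not a multiple of $v_j^\infty$, so $\xi_1^\infty(w)>0$. Thus replacing $Q_j^\infty$ by $Q$ gives a fan.
\end{proof}

\subsection{Nearby fans}

\begin{proposition}\label{prop:stable}
Let $\sC$ be a class and $m'$ a size. Assume:
\begin{itemize}
\item[$(*)$] for every $\phi\in\sC$, every subfan of size $m'$ and every $j$, the leaf of the subfan contains a point at which the $j$-th edge is exact for $\phi$.
\end{itemize}
Let $\phi_\nu\to\phi$ in $\sC$, and let $\phi'_\nu$ be fans of size $m'$ converging to a subfan of $\phi$. Then for large $\nu$, a neighborhood of $v_1'$ in $N(\phi_\nu')$ lies in $\R_+N(\phi_\nu)$.
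\end{proposition}

\begin{proof}
For fans $\phi',\phi$, with all norms taken at $x(f')$, put
$$D(\phi',\phi)=\sum_i\|v_i'-v_i\|+\sum_j\max\{\operatorname{dist}(\eta,\spn Q_j):\eta\in\spn Q'_j,\ \|\eta\|\le1\}.$$
This is continuous and $G$-invariant, and it vanishes exactly when $\phi'$ is a subfan of $\phi$. Below, $\phi\in\sC$ and $\phi'$ has size $m'$. We omit the sequence index.

\smallskip
\emph{Step 1: there is $0<\delta<1/2$ such that if $D(\phi',\phi)\le\delta$ and $v_j'=v_j$ for all $j\geq2$, then $Q_j'\subset Q_j$ for all $j$.}

Suppose $D\to0$ along a sequence with $Q'_j\not\subset Q_j$ for a fixed $j$. Rescaling $v_1$ slightly, we have $\xi_1=\xi'_1$. Any non-empty open subset of $\Sigma_j'$ together with $\xi_1$ spans $Q_j'$. So after a small change of base, $\xi_j'\notin Q_j$. Multiply $v_j$ by $s\in(0,1]$, let $x_s$ be the sum of the resulting base of $\phi'$, and put
$$h(s)=\min_{\eta\in\Sigma_j}s^{-1}\|\eta-\xi_j'\|_{x_s}.$$
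This function is continuous, and $h(1)<1$ far along the sequence. If $h$ were bounded as $s\to0$, minimizers would satisfy $\eta(v_1')\to0$. They would then converge to $\xi_j'$, by uniqueness of dual frames, which is impossible. So $h(s)=1$ for some $s$. Move the base of $\phi$ so that its $j$-th coordinate is a minimizer, and renormalize at $x_s$.

The dual frames of $\phi$ stay bounded, and the sum of their limit is interior. So both fans converge, to $\phi^\infty\in\sC$ and $\phi'^\infty$, with the same $v_2,\dots,v_n$ and $\xi_1$. For $l\ne1,j$, elements of $Q'_l$ kill $v_j$, so their norms do not depend on $s$, while the norms of all covectors decrease as $s$ decreases. Therefore $\xi_l'^\infty=\xi_l^\infty$ and $Q_l'^\infty\subset Q_l^\infty$. On the other hand $\xi_j'^\infty\notin Q_j^\infty$, by Lemma \ref{lem:fan}(2) and $h(s)=1$.

Apply $(*)$ to a subfan of $\phi^\infty$ whose $l$-th cone is $Q'^\infty_l$ for $l\neq j$. We obtain $\eta_l\in\Sigma_l'^\infty$ for which the edge $F=K\cap\bigcap_{l\ne1,j}\ker\eta_l$ is exact. It contains the point $z'\in N(\phi'^\infty)$ with coordinates $\eta_l$ and $\xi_j'^\infty$. As $z'$ is extreme, Lemma \ref{lem:fan}(1) gives an element of $\Sigma_j^\infty$ vanishing at $z'$. By uniqueness of dual frames it equals $\xi_j'^\infty$, a contradiction.

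\smallskip
\emph{Step 2: if $D(\phi',\phi)$ is small enough, then $v_1'\in\R_+N(\phi)$.}

Suppose this fails along a sequence with $D\to0$. Let $\phi'_t$ be obtained by multiplying $v_1'$ by $t\ge1$, and let $x_t$ be the sum of its base. Let $h(t)$ be the infimum of $D(\phi'_t,\psi)$ over the changes of base $\psi$ of $\phi$ which fix $v_2,\dots,v_n$. It is continuous in $t$. If $h(t)<\delta$ for all $t$, there are $z_t\in\R_+N(\phi)$ with $\pm(tv_1'-z_t)\le x_t/2$. A limit point of $z_t/t$ lies between $v_1'/2$ and $3v_1'/2$, so it is a positive multiple of $v_1'$. Since $\xi_1(v_1')>0$ and $N(\phi)$ is closed, we get $v_1'\in\R_+N(\phi)$, contrary to assumption.

So $h(t)=\delta$ for some $t$. Renormalize $\phi'_t$ and a near-minimizer $\psi$ at $x_t$. The norms $\|v_j'-v_j\|_{x_t}$, $j\geq2$, do not increase with $t$, so Step 1 applies to the limits. Thus the limit of $\phi_t'$ is a subfan of a change of base of the limit of $\psi$. Lemma \ref{lem:fan}(2) now gives $h(t)\to0$, a contradiction.

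The proposition follows by applying Step 2 to small changes of base of $\phi'_\nu$.
\end{proof}

\section{Periodicity of fans}

The \emph{type} of a fan is the pair $(k,\sum m_j)$, where $k-1$ is its number of petals. Order the finitely many types lexicographically. Let $\sB_\tau$ be the set of frames which, after reordering, carry a fan of type at least $\tau$. It is closed by Lemma \ref{lem:fan}.

\begin{proposition}\label{prop:many}
Let $\tau$ be a type with $k\ge3$. Then $\sB_\tau$ is open in the space of frames. It is covered by finitely many $G$-orbits of periodic sections $Y\oplus X'$, where $Y$ is irreducible symmetric of rank at least $3$ and $X'$ may be $0$. The dual of each frame in $\sB_\tau$ carries, after reordering, a fan with at least two petals.
\end{proposition}

The proof occupies the next two subsections, and is by downward induction on $\tau$. So the union $\sB_>$ of the sets $\sB_{\tau'}$ with $\tau'>\tau$ is open and closed. Fix a size of type $\tau$ with petals $2,\dots,k$, and put $I=\{1,\dots,k\}$. Let $\sC$ be the set of fans of this size with base outside $\sB_>$. It is a class, because leaves are connected.

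\subsection{Fans with several petals}

Let $\phi\in\sC$. By Lemma \ref{lem:growth}, all edges are exact at a residual set of points of $N$. This gives $N$ a simple form.

For a petal $j$, let $\pi_j\colon V\to(\spn Q_j)^*$ be restriction, and let $B_j$ be the dual cone of $Q_j$. Exact edges are isomorphic to $B_j$. So $B_j$ and $Q_j$ are both strictly convex, and hence both have $C^1$ boundary. Put $U_j=\ker\xi_1\cap\ker\xi_j\subset(\spn Q_j)^*$. Then $\partial B_j\cap\{\xi_1=1\}$ is the graph
$$\{\pi_jv_1+u_j+q_j(u_j)\pi_jv_j: u_j\in U_j\}$$
of a strictly convex function $q_j\geq0$ with $q_j(0)=0$, and tangency identifies this graph with $\Sigma_j$. So $N$ is parametrized by $u=(u_2,\dots,u_k)\in U=\bigoplus U_j$. On an exact edge, $\pi_j$ has a linear inverse. By density and continuity,
\begin{equation}\label{eq:leaf}
z(u)=p(u)+\sum_{j=2}^kq_j(u_j)v_j,
\end{equation}
where $p$ is affine in each $u_j$ separately. Note that $u_j$ and $q_j(u_j)=\xi_j(z)$ are linear functions of $z$.

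It follows that $W=\spn N$ contains $v_1,\dots,v_k$, and is spanned by any non-empty open subset of $N$. Condition $(*)$ holds when $m'$ is the size of $\sC$. So by Proposition \ref{prop:stable}, $W$ is locally constant on $\sC$. By compactness there are finitely many $G$-orbits of such $W$, and the stabilizer $\Lambda$ of $W$ acts cocompactly on the set $\sC_W$ of fans in $\sC$ whose leaf spans $W$.

The smallest face containing $K\cap W$ is $F(v_I)$, so $\Lambda$ preserves it. If $k<n$, let $X=X_\gamma$ be given by Lemma \ref{lem:center} for the bases of $\sC_W$. If $k=n$, let $X=K$. The connected set $N$ of extreme vectors lies in one irreducible factor $X_1$ of $X$. Write $X=X_1\oplus X'$. Then $K\cap W\subset X_1\subset F(v_I)$, and $v_{k+1},\dots,v_n\in X'$ for every fan in $\sC_W$.

\begin{lemma}\label{lem:symmetric}
The cone $Y=K\cap W$ is irreducible symmetric of rank $k$, and $Y\oplus X'$ is periodic.
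\end{lemma}

\begin{proof}
Suppose first that $X_1$ is symmetric. Its rank is $k$. An exact edge at a petal lies in $W$, so it is a rank $2$ face of $X_1$. Hence $N$ has the dimension of the manifold of extreme rays of $X_1$, is open in it, and spans $X_1$. Thus $Y=X_1$.

We may therefore assume that $\Aut(X_1)/\R_+$ is discrete. Since $W$ meets $\inte X_1$, the image of $\Lambda$ in $\GL(W)/\R_+$ is discrete as well.

\smallskip
\emph{Step 1: an invariant variety.}
Let $\sC_0$ be a minimal non-empty closed subset of $\sC_W$ invariant under $\Lambda$ and change of base. Suppose that for some fan in $\sC_0$, an open piece of the graph of $q_j$ lies in an algebraic hypersurface. Then $q_j$ is analytic on an open set. Its gradient is injective, so its Hessian is non-degenerate somewhere. Move the base there and multiply $v_j$ by $s\to0$. Up to linear isomorphism, the pointed cones $(B_j,\pi_j(v_1+sv_j))$ converge to a Lorentz cone. Such limits are unique \cite{Benz}, so $B_j$ is Lorentz for some fan in $\sC_0$, and by minimality for all of them.

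Let $J$ be the set of petals for which this does not happen. For the other petals, $q_j$ is a positive definite quadratic form. For a fan in $\sC_0$, every non-empty open subset of $N$ has Zariski closure
\begin{equation}\label{eq:graph}
\Big\{p(u)+\sum_{j\notin J}q_j(u_j)v_j+\sum_{j\in J}t_jv_j: u\in U,\ t_j\in\R\Big\}.
\end{equation}
This is the graph of a polynomial map in the linear coordinates $(u,t)$. Let $Z$ be the Zariski closure of $\R_+N$, so that \eqref{eq:graph} is $Z\cap\{\xi_1=1\}$. By Proposition \ref{prop:stable}, $Z$ is locally constant on $\sC_0$. Fix one value. Its stabilizer $\Lambda_1$ acts cocompactly on the set $\sC_1$ of fans in $\sC_0$ with this value. We claim:
\begin{itemize}
\item[$(\dagger)$] for a base in $\sC_1$ and $\emptyset\ne I'\subsetneq I$, the group $\Lambda_1$ does not preserve $F(v_{I'})$.
\end{itemize}
Otherwise Lemma \ref{lem:center} gives an element for which the connected set $N$ consists of eigenvectors. This element is scalar on $W$, yet has different eigenvalues on $v_i$ for $i\in I'$ and for $i\in I\setminus I'$.

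\smallskip
\emph{Step 2: the set $J$ is empty.}
Suppose not. The subspace $W_0=\{w:Z+\R w\subset Z\}$ is $\Lambda_1$-invariant and contains $v_j$ for $j\in J$. If $W_0\subset\ker\xi_1$, translations by $W_0$ preserve \eqref{eq:graph}. They then preserve the equation $\xi_l=q_l(u_l)$ for each petal $l\notin J$, which forces $\xi_l(W_0)=0$. So $F(v_J)$ is the smallest face containing $K\cap W_0$, contradicting $(\dagger)$.

Thus some $w\in W_0$ has $\xi_1(w)=1$, and the graph \eqref{eq:graph} is a union of lines through $w$. Its defining polynomial map is then affine. So $J=\{2,\dots,k\}$, and $Y=\{w\in W:\pi_jw\in B_j\text{ for all }j\in J\}$. Every proper face of $Y$ is killed by $\xi_1$ or by some $\eta\in\Sigma_j$, $j\in J$. The face $Y\cap\ker\xi_1$ is generated by $v_2,\dots,v_k$, and no such $\eta$ kills it. Each face $Y\cap\ker\eta$ has infinitely many extreme rays, as there is a second petal. So $Y\cap\ker\xi_1$ is the only polyhedral maximal face of $Y$, and is $\Lambda_1$-invariant. This again contradicts $(\dagger)$.

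\smallskip
\emph{Step 3: a homogeneous cone.}
By \eqref{eq:bound}, $z(u)$ grows at most quadratically, so it is a polynomial of degree $2$. Identify $W^*$ with a space $\sP$ of polynomials on $U$. Each is the sum of an affine function, multiples of the $q_j$, and bilinear terms in pairs $u_i,u_j$ with $i\neq j$. As $\sP$ contains the affine functions, it is invariant under translation. So $U$ acts linearly on $W$, by $u\cdot z(u')=z(u+u')$.

Let $Y_0\subset Y$ be the closed convex cone generated by $N$. It is the same for all fans in $\sC_1$, since a dense subset of any other leaf lies in $Z\cap\{\xi_1>0\}=\R_+N$. So $\Lambda_1$ preserves $Y_0$. Also $v_I\in\inte Y_0$. Indeed, a non-negative element of $\sP$ which kills $v_I$ has no constant term and no $q_j$ terms, and so it is zero.

Use $q_j$ to identify $U_j$ with Euclidean space. Up to the orthogonal groups, $\sP$ then depends continuously on the fan in $\sC_1$, and rescaling the $v_j$ acts on $\sP$ by rescaling the $u_j$. Along a generic one-parameter group of rescalings, $\sP$ converges to a subspace invariant under all of them. Renormalizing by $\Lambda_1$, we may thus assume that our fan has $\sP$ invariant. Then a torus $T\cong\R_+^k$ acts on $W$, preserves $\R_+N$, and multiplies $v_i$ by $e^{t_i}$. Its weight spaces $W_{ij}$ have weights $(t_i+t_j)/2$. Writing $A_j$ for elements of the Lie algebra of $U_j$, we have
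$$W_{ii}=\R v_i,\qquad W_{1j}=\{A_jv_1\},\qquad W_{ij}=\spn\{A_iA_jv_1\}\quad(i,j\geq2).$$

The group $H=\Aut(Y_0)$ is semi-algebraic, so it has finite index in a real algebraic group. Let $R$ be its unipotent radical. The cone $Y_0^R$ of fixed vectors is non-zero. (The leading coefficient of a unipotent one-parameter orbit in a closed cone is a fixed vector of that cone; induct along a central series.) This cone is $H$-invariant. Using $T$, it contains $v_i$ whenever $\xi_i$ is non-zero on it. So the smallest face of $K$ containing it is some $F(v_{I'})$, and $(\dagger)$ gives $I'=I$. Then $R$ fixes the interior point $v_I$, whose stabilizer is compact. Hence $R$ is trivial and $H$ is reductive.

Choose an inner product for which the Lie algebra $\mathfrak h$ is self-adjoint \cite{Mos} and $T$ consists of symmetric maps. The map $A_j\mapsto A_j^tv_j\in W_{1j}$ is injective, because $A_j^2v_1$ is a positive multiple of $v_j$ for $A_j\neq0$. So it is onto. Comparing weights gives $A_jv_I=A_jv_1$, and $[A_i,A_j^t]v_I=A_iA_j^tv_j$ for $i\ne j$. Therefore $\mathfrak h\, v_I=W$. The orbit $Hv_I$ is open, and it is closed in $\inte Y_0$ by properness. So $Y_0$ is homogeneous with unimodular automorphism group, hence symmetric \cite{Vin2}. It is irreducible because $N$ is connected, and it has rank $k$, with Jordan frame $v_1,\dots,v_k$.

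\smallskip
\emph{Step 4: cocompactness.}
Let $S=H^\circ/\R_+$, and let $\Delta$ be the discrete subgroup of $S$ coming from $\Lambda_1$. Let $a\in T$ rescale $v_1$ alone. By the Peirce decomposition, its horospherical subgroups have dimension $\sum_{j\geq2}\dim W_{1j}$, so $U$ is one of them. For $h\in TU$, the frame $(hv_1,\dots,hv_k,v_{k+1},\dots,v_n)$ is a base of our fan. Since $\Lambda_1$ is cocompact on $\sC_1$, the image of $TU$ in $\Delta\backslash S$ is relatively compact. As $TU$ is solvable, it preserves a compactly supported probability measure there. By Theorem \ref{thm:MT} this measure is $S$-invariant, so $\Delta\backslash S$ is compact.

Thus $\Lambda_1$ acts cocompactly on $\inte Y_0$ and properly on $\inte Y$. The former is then open and closed in the latter, so $Y=Y_0$. Finally, the subgroup of $\Aut(X)$ preserving $X_1$ and $Y$ is open, and is cocompact on $\inte(Y\oplus X')$. An open subgroup meets a closed cocompact subgroup cocompactly. So $Y\oplus X'$ is periodic.
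\end{proof}

\subsection{Symmetric factors are isolated}

So far we know only that generic edges are exact. Superrigidity removes the exceptions.

\begin{lemma}\label{lem:constant}
Let $X=Y\oplus X'$ be a periodic section, with $Y$ irreducible symmetric of rank at least $3$. For $y\in Y$, $y'\in X'$ and $h\in\Aut(Y)^\circ$, the faces $F(y+y')$ and $F(hy+y')$ of $K$ have the same dimension.
\end{lemma}

\begin{proof}
Rescaling $y$ does not change the face, so assume $\det h=1$. By Theorem \ref{thm:Vey}, the stabilizer of $X$, modulo homotheties of the factors, is virtually a cocompact lattice in a product of simple Lie groups and discrete groups. Such a lattice virtually splits into irreducible lattices and a subgroup of the discrete part. One irreducible lattice lies in a product $S$ of simple factors which includes $\Aut(Y)^\circ/\R_+$. Let $S$ act on $X$ with determinant $1$ on each factor. The commutator subgroup of the preimage of this lattice is an irreducible cocompact lattice $\Delta<S$ contained in $\Gamma$. The preimage $\Lambda'<G$ of the complementary factor commutes with $\Delta$, and with $S$ on $X$. The group $\Delta\Lambda'$ is cocompact on $\inte X$.

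Let $\pi$ be given by Theorem \ref{thm:super} for the inclusion $\Delta<\GL(V)$. Conjugating $\pi$ by an element of $\Lambda'$ gives another such representation $\pi'$. Then $\pi(s)^{-1}\pi'(s)$ is bounded on $\tilde S$. It is polynomial on unipotent one-parameter subgroups, and these generate $\tilde S$, so $\pi=\pi'$. Thus $\Lambda'$ commutes with $\pi$.

For $x_0$ in a compact subset of $\inte X$, cocompactness of $\Delta$ gives $\|w\|_{sx_0}\asymp\|\pi(s)^{-1}w\|_{x_0}$, uniformly in $s\in\tilde S$ and $w\in V$. Any $x\in\inte X$ can be written $\lambda s_1x_0$ with $\lambda\in\Lambda'$ and $s_1\in\tilde S$. Then
$$\|\pi(s)w\|_{sx}=\|\pi(s)\lambda^{-1}w\|_{ss_1x_0}\asymp\|\pi(s_1)^{-1}\lambda^{-1}w\|_{x_0}\asymp\|w\|_x.$$
By \eqref{eq:limit} this persists for $x\in\partial X$. So $\pi(s)$ maps $\spn F(x)$ onto $\spn F(sx)$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:many}]
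Lemma \ref{lem:symmetric} supplies the periodic sections. Let $f$ be the base of a fan in $\sC$, lying in $Y\oplus X'$. Call a frame a \emph{companion} of $f$ if its first $k$ vectors lie in $Y$ and its others are $v_{k+1},\dots,v_n$. The companions form one orbit of $\Aut(Y)^\circ$. Some point of the leaf has all edges exact. So by Lemma \ref{lem:constant}, for every companion the edge $E_{1j}$ is a rank $2$ face of $Y$ if $j\le k$, and has dimension $2$ if $j>k$.

Next we bound the dual edges of a companion $g$. Apply Lemma \ref{lem:growth} to the trivial fan over its dual frame. This shows $\dim E^*_{1j}(g)\le\dim E_{1j}(g^\infty)$, for a renormalized limit $g^\infty$ of rescalings of $g$. We may renormalize within the stabilizer of $Y$ and $X'$. For $j\le k$, Lemma \ref{lem:constant} then gives $\dim E^*_{1j}(g)\le\dim E_{1j}(g)$. Every non-zero boundary point of $E_{1j}(g)$ belongs to a companion differing from $g$ only in places $1$ and $j$, so it is supported by an element of $E_{1j}^*(g)$. Hence restriction identifies $E^*_{1j}(g)$ with the dual cone of $E_{1j}(g)$.

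A non-zero element of $\partial E^*_{1j}(g)$ therefore restricts to a functional of rank $1$ on $Y$. Any $k-1$ such functionals have a common zero in $Y\setminus0$. So the cones $Q_j=E^*_{1j}(g)$ for $j\le k$, with trivial cones for $j>k$, form a fan over $g$ with leaf in $Y$. It belongs to $\sC$, as the set of companions is connected. Consequently $g^\infty$ is a base in $\sC$ too, and $\dim E^*_{1j}(g)=2$ for $j>k$.

Dually, the cones $E_{1j}(g)$ form a fan for $K^*$ over the dual frame of $g$, because replacing each $v_j$, $2\le j\le k$, by a point of $\partial E_{1j}\setminus\R v_1$ gives another companion. As $f$ varies, these fans form a class $\sC^*$, with $k-1$ petals. We have shown that every edge of every fan in $\sC$ or $\sC^*$ is exact. So both classes satisfy $(*)$ with $m'=0$.

Let $f'$ be any frame close to $f$. Apply Proposition \ref{prop:stable} to trivial fans, in both classes, placing each $i\in I$ first in turn. We find that $v'_i\in Y$ and $\xi'_i\in F(\xi_I)$ for $i\in I$. By Lemma \ref{lem:chain}, $F(v_I')=F(v_I)$ and $F(\xi'_I)=F(\xi_I)$. So for $l>k$, the functional $\xi_l'$ kills $Y$, and $F(\xi_I)$ kills $v_l'$. The petals of the fan over the companion $(v_1',\dots,v_k',v_{k+1},\dots,v_n)$ thus also define a fan over $f'$. Hence $f'\in\sB_\tau$, which completes the induction.
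\end{proof}

\subsection{Fans with one petal}

Let $\sB'$ be the set of frames which, after reordering, carry a fan with at least two petals. By Proposition \ref{prop:many} it is open and closed, and duality matches it with the corresponding set for $K^*$.

\begin{proposition}\label{prop:one}
There are finitely many $G$-orbits of periodic sections $E\oplus X'$, with $E$ a strictly convex face of dimension at least $3$, having the following property. Every frame outside $\sB'$ which carries a fan with $m_2>0$ lies in one of them, with $E=F(v_1+v_2)$. For each of these sections there is a projection $P$ of $V$ onto $\spn E$ which preserves $K$ and kills $X'$.
\end{proposition}

\begin{proof}
For $m\ge1$, let $\sD_m$ be the class of fans of size $(m,0,\dots,0)$ with base outside $\sB'$. The edge $E(\phi)=F(v_1+v_2)$ is unaffected by change of base. Call $\phi$ exact if this edge is exact. We show by downward induction on $m$ that the exact fans are closed in $\sD_m$, and that $E$ is locally constant on $\sD_m$.

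First suppose that $m''\geq m$ and that the exact fans in $\sD_{m''}$ are closed. They form a class, which satisfies $(*)$ for the size $(m,0,\dots,0)$. For $j=2$ this is exactness. For $j>2$, failure of $(*)$ would let us apply Lemma \ref{lem:growth} to the subfan, producing a fan with two petals and base outside $\sB'$. Any two points of a leaf generate the face $E$. So by Proposition \ref{prop:stable}, $E$ is constant on a neighborhood in $\sD_m$ of any subfan of an exact fan in $\sD_{m''}$.

Now let $\phi\in\sD_m$ be inexact, and let $\sC$ be the smallest class containing it. Choose $\psi\in\sD_{m''}$ having a subfan in $\sC$, with $m''$ maximal. Lemma \ref{lem:growth} applies to these fans with $j=2$ at every base, since $z+v_2$ stays in the interior of a fixed face. It shows that $m''>m$ and that $\psi$ is exact. By induction, $\sC$ meets the set $\mathscr{O}$ of fans in $\sD_m$ near which $E$ is constant of dimension greater than $m+2$. The complement of $\mathscr{O}$ is a class, by Lemma \ref{lem:fan}(2). So $\phi\in\mathscr{O}$. Hence the exact fans are closed, and the previous paragraph with $m''=m$ finishes the induction. The argument also shows that every value of $E$ is the edge of an exact fan.

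By compactness there are finitely many orbits of faces $E$, and the stabilizer of $E$ is cocompact on the fans in $\bigcup\sD_m$ with edge $E$. Lemma \ref{lem:center} places all their bases in a section $X_\gamma$. The leaf of an exact fan is connected and spans $E$, so $E$ is a factor: $X_\gamma=E\oplus X'$. The eigenvalue $\lambda$ of $\gamma$ on $E$ exceeds those on $X'$. So the powers of $\gamma/\lambda$ send an interior point of $X_\gamma$ to a sequence converging in $E$. They are therefore bounded, and any limit point serves as $P$.
\end{proof}

\section{The structure of top-dimensional flats}\label{sec:main}

\subsection{Hinges and minimal sets}

Let $\sX$ consist of the sections from Propositions \ref{prop:many} and \ref{prop:one}. Part (1) of the Main Theorem holds by construction. Being finitely many orbits of periodic sections, $\sX$ is locally finite.

\begin{proof}[Proof of the Main Theorem, part (2)]
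A frame in a member of $\sX$ has two vertices spanning a line of a strictly convex face of the distinguished factor. A plane section of that face through the line forms a hinge with the other vertices. So such frames are hinged. In particular, any frame carrying a non-trivial fan is hinged.

Conversely, let $f$ lie in a hinge $Q\oplus\R_{\geq0}v_3\oplus\dots\oplus\R_{\geq0}v_n$. Then $Q$ is the petal of a fan for $K^*$ over the dual frame. So the dual frame lies in a hinge of $K^*$, which in turn gives a non-trivial fan over a reordering of $f$. Thus $f$ lies in a member of $\sX$. A hinge is covered by hinged flats, so by local finiteness one member contains an open subset of it, and hence all of it.
\end{proof}

We write $\sB$ for the closed set of hinged frames. For $t\in\R^n$, let $e^tf=(e^{t_i}v_i)_i$.

\begin{lemma}\label{lem:separate}
Let $f_\nu$ and $f'_\nu$ span different flats and converge to the same frame. After passing to a subsequence and reordering, there are $R_\nu\to\infty$ with the following property. If $|s_\nu|\le R_\nu/4$ and
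$$t=(s_\nu+R_\nu/2,\ s_\nu-R_\nu/2,\ 0,\dots,0),$$
then in any renormalized limit of $e^tf_\nu$, the vectors $e^{t_1}v_1'$ subconverge to an extreme vector of $E_{12}$ which is not proportional to either vertex.
\end{lemma}

\begin{proof}
The non-negative matrix $a_{ij}=\xi_j(v_i')$ tends to the identity. By Lemma \ref{lem:frame} it is not diagonal. Reorder so that its largest off-diagonal entry is $a_{12}=e^{-R_\nu}$. Rescaling both frames by $e^t$ multiplies $a_{ij}$ by $e^{t_i-t_j}$. Now $a_{12}=1$, and the other off-diagonal entries are at most $e^{-R_\nu/4}$. By \eqref{eq:bound}, $e^tf_\nu'$ subconverges after renormalization. In the limit $v_i'=v_i$ for $i\ge2$, while $v_1'\in E_{12}$ has $\xi_1(v_1')=\xi_2(v_1')=1$. The sum of these vectors is interior, so they form a frame, and $v_1'$ is extreme.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (3)]
Suppose the flat spanned by $f$ is not isolated in $\sF$. By Lemma \ref{lem:separate}, a renormalized limit of rescalings of $f$ has an edge of dimension at least $3$. By Lemma \ref{lem:growth} for the trivial fan, a further limit carries a non-trivial fan, and so is hinged. Hence a closed invariant set without hinged flats consists of isolated points of $\sF$. Only finitely many of them meet a given compact subset of $\Omega$. So they form finitely many orbits and are periodic. Their quotients are virtual tori by Bieberbach's theorem.

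A minimal set containing a hinged flat meets the closed invariant set of flats lying in the orbit of one member of $\sX$. It is then contained in that set.
\end{proof}

\subsection{Invariant measures}

For measures we need more: a flat which is not isolated must stay near $\sB$ on a definite proportion of certain large balls.

\begin{proof}[Proof of the Main Theorem, part (4)]
Let $\mu$ be ergodic. If $\mu(\sB)>0$, ergodicity selects one orbit of members of $\sX$. So suppose $\mu(\sB)=0$. Then the support of $\mu$ misses the open set $\sB'$. Choose $f$ in the support whose averages over large balls converge to $\mu$. If the flat of $f$ is isolated, the orbit of $f$ is open and has full measure. An $\R^r$-orbit with a finite invariant measure is compact, and we are done.

Otherwise apply Lemma \ref{lem:separate} with $f_\nu=f$. We will find $c>0$ and balls of radius $cR_\nu$ in $\R^n$, centered within distance $R_\nu$ of $0$, on which $e^tf$ approaches $\sB$ uniformly modulo $G$. This gives all neighborhoods of $\sB$ a common positive lower bound in measure, contradicting $\mu(\sB)=0$.

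Let $\sB_{12}$ be the set of frames lying in a section $E\oplus X'$ of Proposition \ref{prop:one}, with $v_1,v_2\in E$. Such a frame determines the projection $P$. Indeed, if $\eta$ supports $E$ at $b\in\partial E$, then $\eta\circ P\in K^*$ kills $b,v_3,\dots,v_n$, and so is determined by Lemma \ref{lem:frame}. By local finiteness, $\sB_{12}$ is closed and $P$ is locally constant on it.

\smallskip
\emph{Step 1: a long segment near $\sB_{12}$.}
Dropping $\nu$, write the frames of Lemma \ref{lem:separate} as $g_s=(e^su_1,e^su_2,u_3,\dots,u_n)$ for $|s|\le R/4$. Put $y=u_1+u_2$ and $\sigma=u_3+\dots+u_n$. The norms
$$|w|_s=e^s\|w\|_{x(g_s)}=\|w\|_{y+e^{-s}\sigma}$$
increase with $s$. Three distinct extreme rays are independent. So by Lemma \ref{lem:separate}, these norms are uniformly comparable on $L=\spn(v_1,v_2,v_1')$. The logarithm of the volume of their unit ball in $L$ is therefore monotone with bounded total variation. Given $\epsilon>0$, it varies by at most $\epsilon$ on some interval of length at least $c(\epsilon)R$.

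Consider a renormalized limit of frames $g_s$ at the centers of ever longer intervals on which the variation tends to $0$. In the limit, $L\subset\spn E_{12}$, and $\|\cdot\|_{y+\sigma}=\|\cdot\|_y$ on $L$ by \eqref{eq:limit}. Let $b\in\partial(K\cap L)$ be non-zero, scaled so that $b\le y$. Then $\|y-b\|_y=1$. If $b+\sigma$ were interior to $K$, we would have $\|y-b\|_{y+\sigma}<1$. So $b+\sigma\in\partial K$, and $K\cap L$ forms a hinge with the last $n-2$ vertices. The limit frame is outside $\sB'$. Applying Proposition \ref{prop:one} to $K^*$ and then to $K$, as in part (2), puts it in $\sB_{12}$.

Hence for every $\delta>0$ there is $c_1>0$ such that, for large $\nu$, the frames $g_s$ are $\delta$-close to $\sB_{12}$ on an interval $[s_0,s_1]$ of length $c_1R$. Closeness is measured by $\|\cdot\|_{x(g_s)}$. For small $\delta$ the nearby frames all have the same $P$, and $P$ has operator norm at most $2$ at each $x(g_s)$.

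\smallskip
\emph{Step 2: exponential closeness at the midpoint.}
For a frame $g=(w_1,\dots,w_n)$ put
$$\Theta(g)=\sum_{i\le2}\|w_i-Pw_i\|_{x(g)}+\sum_{l\ge3}\|Pw_l\|_{x(g)}.$$
Closeness at $s_0$ and positivity of $P$ give $0\le Pu_l\le Px(g_{s_0})\le2e^{s_0}Py$ for $l\ge3$. So $\|Pu_l\|_{x(g_s)}\le4e^{s_0-s}$ on $[s_0,s_1]$.

For a frame in $\sB_{12}$, a non-zero $w\in\ker P$ is not in $\spn E$, so the corresponding norms $|w|_s$ increase to infinity by \eqref{eq:limit}. By compactness there is $\ell$ with $|w|_\ell\ge3|w|_0$ for all such frames and vectors. Taking $\delta$ small, we get $|w|_{s+\ell}\ge2|w|_s$ on our interval, for all $w\in\ker P$. For $w=u_i-Pu_i$ with $i\le2$ we have $|w|_{s_1}\le3$, so $|w|_s$ is exponentially small in $s_1-s$.

Thus $\Theta(g_s)\le e^{-c_2R}$ at the midpoint, for some $c_2>0$ and all large $\nu$. Rescaling by $e^t$ multiplies $\Theta$ by at most $e^{2\max|t_i|}$. So $\Theta\to0$ uniformly on the balls of radius $c_2R/4$ about the midpoints.

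Finally, along any sequence in these balls the renormalized projections $P$ are bounded, since they preserve $K$ and $Px(g)\le(1+\Theta(g))x(g)$. A limit is a projection of rank at least $3$ which preserves $K$, fixes the first two vertices of the limit frame, and kills the others. A plane section of its image through the first two vertices then forms a hinge with the others. So the limit frame is in $\sB$, as required.
\end{proof}

\section{Further questions}

By part (3), only finitely many orbits of $r$-flats avoid any given open invariant neighborhood of the hinged flats. We have not shown that there are only finitely many orbits of periodic $r$-flats outside $\sX$. Infinitely many might be assembled from larger and larger patches, each close to a member of $\sX$. Can this happen?

The theorem also says nothing about flats of dimension less than $r$. Maximality enters through Lemma \ref{lem:frame}, which makes edges strictly convex. Is every minimal set of flats of dimension at least $2$ contained in a closed totally geodesic submanifold which is reducible or locally symmetric of higher rank?

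\end{document}
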